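\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\n}{\mathfrak n}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Residual finiteness of affine Artin--Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Artin--Tits group of every affine Coxeter system is residually finite. We also prove that the pure Artin--Tits group of every Coxeter system of finite rank is residually torsion-free nilpotent, hence bi-orderable.

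Both results come from an action by polynomial automorphisms on sequences in the unipotent radical of a Kac--Moody group. We show that this action recognizes the positive monoid, and we then restrict it to periodic sequences. In affine type these are approximated by rational loops, which form invariant varieties of finite dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m_{st}$ be the order of $st$. The \emph{Artin--Tits group} $A$ has generators $\sigma_s$, $s\in S$, and relations
$$
\underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\qquad(s\ne t,\ m_{st}<\infty).
$$
We write $A^+$ for the submonoid generated by the $\sigma_s$. The \emph{pure} group $P$ is the kernel of the projection $A\to W$.

\subsection{Low elements and the word problem}
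Dehornoy, Dyer and Hohlweg \cite{DDH} introduced low elements to give $A^+$ a finite Garside family, as a step towards the word problem in $A$. For affine $W$, Chapelier-Laget and Hohlweg \cite{CH} identified the low elements with the minimal elements of the Shi regions. Multiplication in the monoid is thus governed by an explicit finite set.

The group is harder to reach, because it is not the group of fractions of $A^+$ when $W$ is infinite. In affine type, McCammond and Sulway \cite{MS} solved the word problem by embedding $A$ in a Garside group with infinitely many generators, and Paolini and Salvetti \cite{PS} proved the $K(\pi,1)$ conjecture. Neither result says whether the group is controlled by finite objects.

\subsection{Finite and nilpotent quotients}
A group is \emph{residually finite} if each nontrivial element survives in a finite quotient. \emph{Residually torsion-free nilpotent} groups are defined in the same way.

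\begin{ques}\label{ques}
Is $A$ residually finite? Is $P$ residually torsion-free nilpotent?
\end{ques}

For finite $W$ both answers are positive. The group $A$ is then linear \cite{Bi,Kr,CW,Di}, and the statement on $P$ is due to Falk and Randell \cite{FR} for braid groups and to Marin \cite{Ma} in general.

In affine type, the groups $\tilde A_n$ and $\tilde C_n$ embed in braid groups (see \cite{Al}), and the groups of rank three are residually finite by work of Squier \cite{Sq}; see also \cite{Ja}. We know of no earlier proof of residual finiteness for the families $\tilde B_n$, $\tilde D_n$ or for $\tilde E_6,\tilde E_7,\tilde E_8,\tilde F_4$. For recent work on the finite quotients of these groups, see \cite{HNRSV}.

\subsection{Main results}
We answer the first part of Question~\ref{ques} in every affine type, and the second part in general.

\begin{thm}\label{thm:rf}
If $(W,S)$ is an affine Coxeter system, then $A$ is residually finite.
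\end{thm}

\begin{thm}\label{thm:nil}
For every Coxeter system of finite rank, $P$ is residually torsion-free nilpotent.
\end{thm}

\begin{cor}\label{cor:order}
Affine Artin--Tits groups are Hopfian. For every Coxeter system of finite rank, $P$ is bi-orderable and $A$ has a left-orderable subgroup of finite index.
\end{cor}

We make no claim on linearity, nor on the residual finiteness of $A$ in indefinite type.

The proofs use a right action $f\mapsto f^g$ of $A$ on a polynomial ring $R$. This ring is a tensor product of \emph{layers} indexed by $\Z$, and $R_{\le k}$ is the subring generated by the layers $m\le k$. Layer $0$ contains an explicit element $\xi$, defined in \S\ref{ss:degrees}, with the following property.

\begin{thm}\label{thm:pos}
Let $(W,S)$ be a Coxeter system of finite rank and $g\in A$. Then $\xi^g\in R_{\le0}$ if and only if $g\in A^+$. In particular, $A$ acts faithfully on $R$.
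\end{thm}

\subsection{Sources of the method}
The action is the classical limit of the braid symmetries of Kashiwara, Kim, Oh and Park \cite{KKOP1,KKOP2}. Their theorem that these symmetries preserve a global basis is our one substantial external input; it is recalled in \S\ref{ss:pointed}. In finite type and period two, the action goes back to De Concini, Kac and Procesi \cite{DKP}.

Reading Garside data from an extreme layer is the method of Brav and Thomas \cite{BT} in finite type. The polytopes of \S\ref{ss:top} are modelled on Mirkovi\'c--Vilonen polytopes \cite{BKT,BKK}.

Structural theorems on arbitrary Artin--Tits groups have been announced by OpenAI; see \cite{OAI} and its companion preprints. As we understand that work, it descends along heights built from the layers of a categorical action, and this general strategy should be credited there. We use none of its results. We do not claim as new the solvability of the word problem, or the mere existence of a faithful action. The point of our action is that it has finite-dimensional and unipotent approximations.

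\subsection{Outline of the article}
In \S\ref{se:unfold} we attach a symmetric Cartan matrix to $(W,S)$. In \S\ref{se:chains} we construct the action and study the top layer of a polynomial. The core of the article is the \emph{descent theorem} (Theorem~\ref{thm:descent}), a connectivity statement for the cosets of standard parabolic subgroups. It is proved by induction on the rank: \S\ref{se:descent} treats the reducible and the infinite parabolic subgroups, and \S\ref{se:spherical} the irreducible finite ones. The main results are deduced in \S\ref{se:proofs}.

\section{Coxeter systems and their unfoldings}\label{se:unfold}

In this section we fix notation and relate $(W,S)$ to a Kac--Moody root system.

\subsection{Roots and parabolic subgroups}
Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$, with the usual action of $W$ and the form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. Put $\alpha_s^\vee=2B(\alpha_s,\cdot)$. Let $(\omega_s)$ be the basis of $V^*$ dual to $(\alpha_s)$, and write $\varphi_s=\langle\omega_s,\varphi\rangle$ for $\varphi\in V$.

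For $w\in W$, we denote by $\mathbf w\in A^+$ the lift of any reduced word for $w$. The \emph{length} of $g\in A$ is its exponent sum.

For $J\subseteq S$, the subgroup $A_J=\langle\sigma_s\mid s\in J\rangle$ is the Artin--Tits group of $(W_J,J)$, and $A_J\cap A_K=A_{J\cap K}$ \cite{vdL}. Suppose that $W_J$ is finite, with longest element $w_J$, and put $\Delta_J=\mathbf w_J$. Then $A_J$ is a lattice for the order $a\le b\iff a^{-1}b\in A_J^+$. In this lattice $a\sigma_s^{-1}\wedge a\sigma_t^{-1}=a\Delta_{\{s,t\}}^{-1}$ \cite{BS,De}.

\subsection{Unfolding}
The following construction is a variant of those in \cite{Cr,Pa}. For each pair $e=\{s,t\}$ with $3<m_{st}<\infty$, put $T_e=\{1,\dots,m_{st}-1\}$ and $\nu_e(a)=\sin(a\pi/m_{st})$. Let $\Omega=\prod_eT_e$, and set
$$
I=S\times\Omega,\qquad I_s=\{s\}\times\Omega,\qquad I_J=J\times\Omega,\qquad \nu_{(s,x)}=\prod_e\nu_e(x_e)>0 .
$$
Define a symmetric generalized Cartan matrix $(a_{ij})_{i,j\in I}$ as follows. For distinct $i=(s,x)$ and $j=(t,y)$:
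\begin{itemize}
\item $a_{ij}=-1$ if $m_{st}=3$ and $x=y$;
\item $a_{ij}=-1$ if $e=\{s,t\}$ is as above, $|x_e-y_e|=1$, and the other coordinates of $x$ and $y$ agree;
\item $a_{ij}=-2$ if $m_{st}=\infty$ and $x=y$;
\item $a_{ij}=0$ in all other cases.
\end{itemize}
Let $Q=\bigoplus\Z\alpha_i$, $W'$ and $A'$ be the root lattice, Weyl group and Artin--Tits group of this matrix, and let $Q^+=\sum\mathbb N\alpha_i$. If all $m_{st}$ with $s\neq t$ lie in $\{2,3,\infty\}$, then $I=S$ and $A'=A$.

Define $\pr:Q\to V$ by $\pr(\alpha_i)=\nu_i\alpha_s$ for $i\in I_s$. For $i\in I_s$ and $\beta\in Q$, the addition formula for the sine gives
\begin{equation}\label{eq:fold}
\sum_{j\in I_t}a_{ij}\nu_j=2B(\alpha_s,\alpha_t)\nu_i,\qquad\text{hence}\qquad
\langle\alpha_s^\vee,\pr\beta\rangle=\sum_{j\in I_s}\nu_j\langle\alpha_j^\vee,\beta\rangle .
\end{equation}
We view $V^*$ as a space of linear forms on $Q$ by means of $\pr$.

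\begin{lem}\label{lem:unfold}
The assignments $s\mapsto\prod_{i\in I_s}s_i$ and $\sigma_s\mapsto\prod_{i\in I_s}\sigma_i$ define homomorphisms $W\to W'$ and $A\to A'$, and $\pr$ is $W$-equivariant. Moreover:
\begin{enumerate}
\item the image of $\mathbf w$ is the lift of the image of $w$;
\item if $W_J$ is finite, then $w_J$ maps to the longest element of $W'_{I_J}$;
\item if $W$ is irreducible affine, then every component of $I$ is of affine type.
\end{enumerate}
\end{lem}

\begin{proof}
The $s_i$ with $i\in I_s$ commute. If $2<m_{st}<\infty$, then $I_s\cup I_t$ is a disjoint union of diagrams of type $A_{m_{st}-1}$, in each of which $st$ maps to a Coxeter element. This gives $W\to W'$, and equivariance follows from Eq.~\eqref{eq:fold}.

For $i\in I_s$ we have $\pr(w\alpha_i)=\nu_iw\alpha_s$, so the roots $w\alpha_i$ and $w\alpha_s$ have the same sign. Hence reduced words map to reduced words. This gives $A\to A'$, (1) and (2).

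For (3), let $\delta\in V$ have positive coordinates and satisfy $B(\delta,\cdot)=0$. By Eq.~\eqref{eq:fold}, $\sum_s\sum_{i\in I_s}\delta_s\nu_i\alpha_i$ is a positive null vector of $(a_{ij})$. Apply \cite[Corollary~4.3]{Kac} to each component.
\end{proof}

\section{The action on chains}\label{se:chains}

We now let $A'$, and therefore $A$, act on a polynomial ring. We refer to \cite{Kac,Ku} for Kac--Moody algebras and groups.

\subsection{Chains}\label{ss:action}
Let $\mathfrak g=\n^-\oplus\mathfrak h\oplus\n$ be the complex Kac--Moody algebra of $(a_{ij})$, with Chevalley generators $e_i,f_i$. Let $\vartheta$ be its Chevalley involution, so $\vartheta(e_i)=-f_i$. Put
$$
x_i(a)=\exp(ae_i),\qquad y_i(a)=\exp(af_i),\qquad \bar s_i=x_i(-1)y_i(1)x_i(-1).
$$
The automorphisms $\Ad\bar s_i$ satisfy the braid relations and commute with $\vartheta$. They define $\Ad\bar w$ for $w\in W'$, which we write as a conjugation.

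Let $U$ be the pro-unipotent group of $\n$. Its coordinate ring $\C[U]$ is the graded dual of the enveloping algebra $\cU=\cU(\n)$, and it is a polynomial ring graded by $Q^+$. Let $\chi_i\in\C[U]$ be the element of weight $\alpha_i$ with $\chi_i(x_i(a))=a$.

For $w\in W'$, let $U_w$ and $U^w$ be the subgroups attached to $\n_w=\n\cap\bar w\n^-\bar w^{-1}$ and $\n^w=\n\cap\bar w\n\bar w^{-1}$. Multiplication identifies $U$ with $U_w\times U^w$ and with $U^w\times U_w$. We write $U_i=U_{s_i}$. The formula $\theta_w(p)=\vartheta(\bar wp\bar w^{-1})$ defines an isomorphism $\theta_w:U_{w^{-1}}\to U_w$.

A \emph{chain} is a sequence $u=(u_m)_{m\in\Z}$ in $U$. Given $w\in W'$, write $u_m=q_mp_m$ with $q_m\in U^{w^{-1}}$ and $p_m\in U_{w^{-1}}$, and put
\begin{equation}\label{eq:action}
(\mathbf w\cdot u)_m=\theta_w(p_{m-1})\;\bar wq_m\bar w^{-1}.
\end{equation}
The two factors lie in $U_w$ and $U^w$, so this is a bijection on chains. For $w=s_i$ it reads
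\begin{equation}\label{eq:simple}
(\sigma_i\cdot u)_m=x_i(a_{m-1})\,\bar s_i\,u_m\,x_i(-a_m)\,\bar s_i^{-1},\qquad a_m=\chi_i(u_m).
\end{equation}

\begin{prop}
Eq.~\eqref{eq:action} defines an action of $A'$ on chains.
\end{prop}

\begin{proof}
Suppose $\ell(vw)=\ell(v)+\ell(w)$. Write $u_m=q_m(\bar w^{-1}p_m\bar w)p'_m$ with $q_m\in U^{(vw)^{-1}}$, $p_m\in U_{v^{-1}}$ and $p'_m\in U_{w^{-1}}$. Then
$(\mathbf w\cdot u)_m=\theta_w(p'_{m-1})\,(\bar wq_m\bar w^{-1})\,p_m$,
and the first two factors lie in $U^{v^{-1}}$. Applying $\mathbf v$ gives
$$
\theta_v(p_{m-1})\;\bar v\theta_w(p'_{m-1})\bar v^{-1}\;\bar v\bar wq_m\bar w^{-1}\bar v^{-1}.
$$
The product of the first two factors is $\theta_{vw}(\bar w^{-1}p_{m-1}\bar w\,p'_{m-1})$. So the maps attached to $v$ and $w$ compose to the map attached to $vw$, and the braid relations follow.
\end{proof}

Let $R=\bigotimes_{m\in\Z}\C[U]$ be the ring of polynomial functions on chains, with the right action $f^g(u)=f(g\cdot u)$. The $m$-th factor is \emph{layer} $m$, and $\chi_{i,m}(u)=\chi_i(u_m)$. We say that $f$ \emph{involves the letter $i$ in layer $m$} if $\alpha_i$ occurs in the layer-$m$ weight of some homogeneous component of $f$. The following facts are immediate from Eqs.~\eqref{eq:action} and \eqref{eq:simple}.
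\begin{itemize}
\item The action commutes with the shift of layers. We have $(R_{\le k})^{\mathbf w}\subseteq R_{\le k}$ and $(R_{\le k})^{\mathbf w^{-1}}\subseteq R_{\le k+1}$.
\item For $j\ne i$ and each $m$, the generator $\sigma_j$ preserves the grading of $R$ by the coefficient of $\alpha_i$ in layer $m$.
\item The group $H=\operatorname{Hom}(Q,\{\pm1\})$ acts on $U$, hence diagonally on chains, and $\sigma_i\circ h=s_i(h)\circ\sigma_i$ for $h\in H$.
\end{itemize}

\begin{ex}[Type $A_2$]\label{ex:A2}
Let $a_m,b_m,c_m$ be the entries $(1,2)$, $(2,3)$, $(1,3)$ of the unipotent matrix $u_m$. Then $\sigma_1$ and $\sigma_2$ send $(a_m,b_m,c_m)$ respectively to
$$
(a_{m-1},\ c_m,\ a_{m-1}c_m-b_m)\qquad\text{and}\qquad(a_mb_m-c_m,\ b_{m-1},\ a_m).
$$
\end{ex}

\subsection{Pointed polynomials}\label{ss:pointed}
The ring $R$ is graded by \emph{multi-weights} $(\beta_m)_{m\in\Z}$. We order them by $(\beta_m)\le(\beta'_m)$ if $\beta'_m-\beta_m\in Q^+$ for all $m$.

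\begin{defi}
A polynomial $f\in R$ is \emph{pointed} if it has a largest multi-weight, and if its component of that multi-weight, called its \emph{leading term}, is a pure tensor $\bigotimes_mf_m$.
\end{defi}

Products of pointed polynomials are pointed. In Example~\ref{ex:A2}, $b_0^{\sigma_1^2}=a_{-1}c_0-b_0$ is pointed.

The \emph{bosonic extension} $\widehat{\mathcal A}$ is the $\mathbb Q(q^{1/2})$-algebra with generators $f_{i,m}$ ($i\in I$, $m\in\Z$), subject to the quantum Serre relations for each fixed $m$ and to
\begin{equation}\label{eq:boson}
f_{i,m}f_{j,n}=q^{(-1)^{n-m+1}a_{ij}}f_{j,n}f_{i,m}+\delta_{ij}\delta_{n,m+1}(1-q^2)\qquad(m<n).
\end{equation}
We use the following results, which hold for every symmetrizable Cartan matrix.

\begin{thm}[Kashiwara--Kim--Oh--Park \cite{KKOP1,KKOP2}]\label{thm:KKOP}\
\begin{enumerate}
\item For each $m$, the $f_{i,m}$ generate a copy of the quantum unipotent coordinate ring. The ordered products of dual canonical basis elements, one from each layer, form a basis of $\widehat{\mathcal A}$. Over $\Z[q^{\pm1/2}]$ they span a subalgebra which specializes at $q^{1/2}=1$ to a form of $R$, with $f_{i,m}\mapsto\chi_{i,m}$.
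\item The Kazhdan--Lusztig algorithm, applied to these products (normalized by powers of $q^{1/2}$) and to the bar anti-involution fixing the $f_{i,m}$, yields a basis of this subalgebra: the \emph{global basis}. It contains the $f_{i,m}$.
\item There are algebra automorphisms $\mathbf T_i$ such that $\mathbf T_if_{i,m}=f_{i,m+1}$, and $\mathbf T_if_{j,m}$ is given for $j\neq i$ by Lusztig's formula in layer $m$. They permute the global basis.
\end{enumerate}
\end{thm}

The automorphism $\mathbf T_i^{-1}$ specializes to $f\mapsto f^{\sigma_i}$. Indeed, in each layer it restricts to Lusztig's isomorphism between the kernels of the two $q$-derivations attached to $i$ \cite[\S38.1]{Lu}. At $q=1$ these kernels are the left and the right $U_i$-invariants in $\C[U]$. Lusztig's isomorphism deforms $\Ad\bar s_i$ and is compatible with the form defining the dual basis \cite[\S38.2]{Lu}, so it specializes to conjugation by $\bar s_i$ on $U^{s_i}$. Finally, $\C[U]$ is generated by $\chi_i$ and the left invariants, and $\chi_{i,m}^{\sigma_i}=\chi_{i,m-1}$.

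Conventions do not matter here. Exchanging left and right amounts to applying the anti-automorphism of $U$ that fixes each $x_i(a)$. Another choice of signs for $\bar s_i$ changes $f^g$ only by an element of $H$.

\begin{prop}\label{prop:pointed}
Let $g\in A'$.
\begin{enumerate}
\item Each $\chi_{i,0}^g$ is pointed.
\item Let $j\in I$ and $k\in\Z$. If no $\chi_{i,0}^g$ involves the letter $j$ in a layer above $k$, then no element of $(R_{\le0})^g$ does.
\item Suppose that, for each $i$, the leading term of $\chi_{i,0}^g$ is a multiple of some $\chi_{i,m_i}$. Then $\chi_{i,0}^g$ equals its leading term, and $m_i=m_j$ whenever $a_{ij}<0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbf T$ be the product of $\mathbf T_i^{\pm1}$ that specializes to the action of $g$.

(1) By Eq.~\eqref{eq:boson}, reordering a monomial multiplies it by a power of $q$ and adds terms of smaller multi-weight. So multi-weights define a filtration of the algebra $\widehat{\mathcal A}$, and each normalized ordered product is bar-invariant modulo terms of smaller multi-weight. A global basis element is therefore an ordered product plus terms of smaller multi-weight, and its specialization is pointed. This applies to $\mathbf Tf_{i,0}$.

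(2) The elements of $\widehat{\mathcal A}$ not involving $j$ above layer $k$ form a subalgebra. It contains $\mathbf Tf_{i,0}$, since the leading term survives specialization. By shifting, it contains $\mathbf Tf_{i,m}$ for all $m\le0$. Hence it contains the image under $\mathbf T$ of all layers $m\le0$, and we specialize.

(3) The global basis element $\mathbf Tf_{i,0}$ has the same leading term as $f_{i,m_i}$, so the two are equal. If $a_{ij}<0$, then $f_{i,0}$ and $f_{j,0}$ do not commute up to a scalar. By Eq.~\eqref{eq:boson}, $f_{i,m}$ and $f_{j,n}$ do when $m\ne n$.
\end{proof}

\subsection{The top layer}\label{ss:top}
Fix $k\in\Z$ and let $0\ne f\in R_{\le k}$. The \emph{top space} $E(f)$ is the smallest subspace of $\C[U]$ such that $f\in R_{\le k-1}\otimes E(f)$. Its \emph{weights} are the weights of the homogeneous components of its elements. Put
$$
\Pi(f)=\{\beta\in Q^+\mid E(f)\text{ does not vanish on }\cU\cdot\cU_\beta\}.
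$$
This finite set contains the weights of $E(f)$, and each of its elements lies below such a weight. For a real linear form $x$ on $Q$, let $\eta_f(x)=\max_{\beta\in\Pi(f)}\langle x,\beta\rangle$.

\begin{lem}\label{lem:top}
Let $0\neq f\in R_{\le k}$ and $w\in W'$.
\begin{enumerate}
\item The space $E(f^{\mathbf w})$ is spanned by the functions $qp\mapsto e(p'\bar wq\bar w^{-1})$, where $e\in E(f)$ and $p'\in U_w$. In particular it depends only on $E(f)$ and $w$.
\item We have $f^{\mathbf w^{-1}}\in R_{\le k}$ if and only if $E(f)$ consists of right $U_{w^{-1}}$-invariants.
\item If $\langle x,\alpha_i\rangle\ge0$ for all $i$, then the maximum of $x$ on the weights of $E(f^{\mathbf w})$ is $\eta_f(wx)$.
\item If $E(f)$ consists of right $U_i$-invariants and $\langle x,\alpha_i\rangle\ge0$, then $\eta_f(s_ix)\ge\eta_f(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the notation of Eq.~\eqref{eq:action}, the data $(u_m)_{m<k}$ are equivalent to the data $((\mathbf w\cdot u)_m)_{m<k}$ together with $p_{k-1}$. So $\theta_w(p_{k-1})$ varies in $U_w$ independently of the lower layers of $\mathbf w\cdot u$, which gives (1). Likewise, $((\mathbf w\cdot u)_m)_{m\le k}$ is equivalent to $(u_m)_{m<k}$ together with $q_k$, which gives (2).

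(3) By (1), the weights of $E(f^{\mathbf w})$ are the $w^{-1}\gamma$, where $\gamma$ is the weight of a homogeneous $z\in\cU(\n^w)$ such that $E(f)$ does not vanish on $\cU(\n_w)z$. Such a $\gamma$ lies in $\Pi(f)$.

Conversely, suppose that $E(f)$ does not vanish on $y'y$, where $y\in\cU_\beta$. By the Poincar\'e--Birkhoff--Witt theorem, we may assume that $y=y_1z_1$ with homogeneous $y_1\in\cU(\n_w)$ and $z_1\in\cU(\n^w)$. Expanding $y'y_1$ in the same way, we find that $E(f)$ does not vanish on some $y_2z_2z_1$ with $y_2\in\cU(\n_w)$ and $z_2\in\cU(\n^w)$ homogeneous. The form $wx$ is nonpositive on the roots of $\n_w$ and nonnegative on those of $\n^w$. Hence the weight $\gamma$ of $z_2z_1$ satisfies $\langle wx,\gamma\rangle\ge\langle wx,\beta\rangle$.

(4) Let $\beta\in\Pi(f)$ and $n=\langle\alpha_i^\vee,\beta\rangle$. If $n\le0$, then $\langle s_ix,\beta\rangle\ge\langle x,\beta\rangle$. Suppose $n>0$. The space $E(f)$ vanishes on $\cU e_i$. The quotient $\cU/\cU e_i\cong\cU(\n^{s_i})$ is an integrable $\mathfrak{sl}_2$-module for the adjoint action, and $e_i$ acts on it by left multiplication. So $e_i^n$ maps its weight space $s_i\beta$ onto its weight space $\beta$. Thus $s_i\beta\in\Pi(f)$, and $\langle s_ix,s_i\beta\rangle=\langle x,\beta\rangle$.
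\end{proof}

We now return to the group $A$. If $f^{\sigma_s^{-1}}$ and $f^{\sigma_t^{-1}}$ lie in $R_{\le k}$, then by Lemma~\ref{lem:top}(2) the space $E(f)$ is killed on the right by all $e_i$ with $i\in I_s\cup I_t$. It is then killed by the Lie algebra that they generate. Hence
\begin{equation}\label{eq:diamond}
f,\ f^{\sigma_s^{-1}},\ f^{\sigma_t^{-1}}\in R_{\le k}\quad\Longrightarrow\quad f^{\mathbf w^{-1}}\in R_{\le k}\ \text{ for all }w\in W_{\{s,t\}}.
\end{equation}

\begin{lem}\label{lem:meet}
Let $W_J$ be finite and $0\ne f\in R$. The set $Z=\{a\in A_J\mid f^a\in R_{\le k}\}$ satisfies $ZA_J^+\subseteq Z$ and is closed under meets.
\end{lem}

\begin{proof}
The first claim is clear. Let $a,b\in Z$ and let $z\ge a,b$. We show that $a\wedge b\in Z$ by induction on the length of $(a\wedge b)^{-1}z$. This is clear if $z\in\{a,b\}$.

Otherwise, choose $s,t\in J$ with $z\sigma_s^{-1}\ge a$ and $z\sigma_t^{-1}\ge b$. By Eq.~\eqref{eq:diamond}, the element $d=z\sigma_s^{-1}\wedge z\sigma_t^{-1}$ lies in $Z$, and $d\ge a\wedge b$. The induction hypothesis with upper bound $z\sigma_s^{-1}$ gives $a\wedge d\in Z$. With upper bound $z\sigma_t^{-1}$, it then gives $a\wedge b=(a\wedge d)\wedge b\in Z$.
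\end{proof}

\section{The descent theorem: reducible and infinite residues}\label{se:descent}

We turn the degrees of one polynomial into functions on the cosets of the maximal standard parabolic subgroups of $A$, and we study their sublevel sets.

\subsection{Degrees of vertices}\label{ss:degrees}
We call the elements of $A$ \emph{chambers}. A \emph{gallery} is a sequence of chambers in which each term is obtained from the previous one by right multiplication by some $\sigma_s^{\pm1}$. A \emph{$J$-residue} is a coset $\cC=gA_J$. A \emph{vertex of type $s$} is a coset $(g,s):=gA_{S\setminus\{s\}}$.

The \emph{vertices of $\cC$} are the $(h,s)$ with $h\in\cC$ and $s\in J$. Two distinct vertices of $\cC$ are \emph{adjacent} if they contain a common chamber of $\cC$; \emph{paths} refer to this adjacency. If $y$ is a vertex of $\cC$ of type $s$, then $\cC\cap y$ is a $(J\setminus\{s\})$-residue, whose vertices are the neighbours of $y$.

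The \emph{boundary vertices} of $\cC$ are the $(g,s)$ such that $s\notin J$ and $s$ fails to commute with some element of $J$. They do not depend on $g\in\cC$.

Put
$$
\xi=\prod_{i\in I}\chi_{i,0}.
$$
By Proposition~\ref{prop:pointed}(1), $\xi^g$ is pointed for every $g\in A$. Let $\beta_m(g)\in V$ be the image under $\pr$ of its leading weight in layer $m$, and set
$$
d_m(g,s)=\langle\omega_s,\beta_m(g)\rangle\ge0 .
$$
This number is the degree of $\xi^g$ for a grading preserved by $A_{S\setminus\{s\}}$, so it depends only on the vertex $(g,s)$. A vertex $v$ is \emph{$k$-bounded} if $d_m(v)=0$ for all $m>k$. Thus $\xi^g\in R_{\le k}$ if and only if all the vertices $(g,s)$ are $k$-bounded.

\begin{defi}\label{def:level}
A \emph{level} for a $J$-residue $\cC$ is a pair $(k,\varphi)\in\Z\times V$ such that:
\begin{enumerate}
\item each boundary vertex $v$ of $\cC$, of type $s$, is $k$-bounded and satisfies $d_k(v)=\varphi_s$;
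\item $B(\alpha_s,\varphi)\le0$ for all $s\in J$.
\end{enumerate}
A vertex $y$ of $\cC$ of type $s$ is \emph{below} the level if it is $k$-bounded and $d_k(y)<\varphi_s$. It is \emph{on} the level if it is $k$-bounded and $d_k(y)=\varphi_s$. We denote by $Z_k(\cC)$ the set of $h\in\cC$ such that $(h,s)$ is $k$-bounded for all $s\in J$.
\end{defi}

If the boundary vertices of $\cC$ are $k$-bounded, then a level $(k,\varphi)$ exists: define $\varphi$ by (1), with all other coordinates zero.

\begin{thm}[Descent theorem]\label{thm:descent}
Let $(k,\varphi)$ be a level for a $J$-residue $\cC$.
\begin{enumerate}
\item[(a)] Any two vertices below the level are joined by a path of vertices below the level.
\item[(b)] If some vertex is below the level, then every vertex on the level has a neighbour below the level.
\item[(c)] If $Z_k(\cC)\ne\emptyset$, then $Z_k(\cC)$ is connected by galleries and meets every $k$-bounded vertex of $\cC$.
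\end{enumerate}
\end{thm}

We proceed by induction on $|J|$, the case $J=\emptyset$ being trivial. In the rest of this section and in \S\ref{se:spherical}, the theorem is assumed for all proper subsets of $J$.

\subsection{The reducible case}
Suppose that $J=J_1\sqcup J_2$, where $J_1$ and $J_2$ are nonempty and commute. The vertices of $\cC=gA_J$ are those of $gA_{J_1}$ and those of $gA_{J_2}$, and each vertex of the first kind is adjacent to each vertex of the second. The pair $(k,\varphi)$ is a level for both residues.

If both residues have a vertex below the level, then (a) and (b) are immediate. If only one does, they follow from the induction hypothesis for that residue and from the same adjacency. Finally, $Z_k(\cC)$ is the product of $Z_k(gA_{J_1})$ and $Z_k(gA_{J_2})$, which gives (c).

\subsection{The irreducible infinite case}
Suppose that $W_J$ is irreducible and infinite. The matrix $(B(\alpha_s,\alpha_t))_{s,t\in J}$ is not positive definite. By the Perron--Frobenius theorem, there is $\rho\in\sum_{s\in J}\R_{>0}\alpha_s$ with $B(\alpha_s,\rho)\le0$ for all $s\in J$. For a vertex $y$ of $\cC$ of type $s$, define
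$$
\hgt(y)=\begin{cases}
\big(k,\ (d_k(y)-\varphi_s)/\rho_s\big)&\text{if $y$ is $k$-bounded},\\
\big(m,\ d_m(y)/\rho_s\big)&\text{if $m>k$ is maximal with }d_m(y)>0 .
\end{cases}
$$
We order heights lexicographically. They form a well-ordered set, because each $d_m(y)$ is an $\mathbb N$-combination of the positive numbers $\nu_i$.

Suppose that $\hgt(y)=(m,t)\ge(k,0)$. Put $\varphi'=\varphi+t\rho$ if $m=k$, and $\varphi'=t\rho$ if $m>k$. Then $(m,\varphi')$ is a level for $\cC\cap y$. A neighbour of $y$ is below this level if and only if its height is smaller than $\hgt(y)$, and on this level if and only if its height equals $\hgt(y)$.

\begin{lem}\label{lem:lower}
Let $y_0,\dots,y_r$ be a path of maximal height $M\ge(k,0)$, with $\hgt(y_0)<M$. Every vertex of height $M$ on the path has a neighbour of smaller height. If also $\hgt(y_r)<M$, then $y_0$ and $y_r$ are joined by a path of maximal height less than $M$.
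\end{lem}

\begin{proof}
Let $y_a,\dots,y_b$ be a maximal run of vertices of height $M$, and put $z_{a-1}=y_{a-1}$. Let $a\le n<b$, and suppose that $y_n$ has a neighbour $z_{n-1}$ of smaller height. Applying (b) to $\cC\cap y_n$ gives a common neighbour $z_n$ of $y_n$ and $y_{n+1}$ of smaller height. This proves the first claim.

If $b<r$, put $z_b=y_{b+1}$. For $a\le n\le b$, statement (a) for $\cC\cap y_n$ joins $z_{n-1}$ to $z_n$ through vertices of height less than $M$. We replace each run by the resulting path.
\end{proof}

Since $|J|\ge2$, any two vertices of $\cC$ are joined by a path. Choose one of least maximal height. If both ends are below the level, Lemma~\ref{lem:lower} shows that this height is less than $(k,0)$, which is (a). If the first end is below the level and the second is on it, this height is $(k,0)$, and the first claim of the lemma gives (b).

For (c), let $h\in Z_k(\cC)$ and let $y$ be a $k$-bounded vertex. Lemma~\ref{lem:lower} gives a path $y_0,\dots,y_r=y$ of $k$-bounded vertices with $h\in y_0$. We have $Z_k(\cC\cap y_n)=Z_k(\cC)\cap y_n$. By the induction hypothesis, if this set is nonempty, then it is connected by galleries and meets $y_{n+1}$. Hence $Z_k(\cC)\cap y$ is nonempty, and all its chambers are joined to $h$ inside $Z_k(\cC)$. This proves (c).

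\section{The descent theorem: finite irreducible residues}\label{se:spherical}

It remains to treat $\cC=gA_J$ with $W_J$ finite and irreducible. We identify $\cC$ with $A_J$, writing $(a,s)$ and $\beta_m(a)$ for $(ga,s)$ and $\beta_m(ga)$. We put $Z=Z_k(\cC)$.

\subsection{Reduction to one top space}\label{ss:reduction}
Let $K$ be the set of $s\notin J$ that commute with $J$. We modify $\xi^g$ in two steps.

First, keep only the components whose weight in layer $k$ has the largest possible coefficient of $\alpha_i$, for every $i\notin I_J$. This operation commutes with $A_J$, and it retains the leading term of each $\xi^{ga}$.

Second, since the boundary vertices are $k$-bounded, only letters of $I_J\cup I_K$ occur in the layers above $k$. The functions in these letters form the tensor product of the functions in $I_J$ and the functions in $I_K$, and $A_J$ acts trivially on the second factor. In the layers above $k$, we evaluate the second factor at a very general point, so that none of the countably many leading terms is lost.

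We obtain $f\in R$ such that, for all $a\in A_J$:
\begin{itemize}
\item $f^a$ involves only letters of $I_J$ above layer $k$, and it involves a letter of $I_s$ there if and only if $(a,s)$ is not $k$-bounded;
\item the weights of $f^a$ in layer $k$ all have the same coordinates outside $I_J$, and there is a largest one, whose image under $\pr$ is $\beta_k(a)$.
\end{itemize}
In particular $Z=\{a\mid f^a\in R_{\le k}\}$. The coordinates $\varphi_s$ with $s\in K$ play no role in the theorem. We choose them so that $\beta_k(a)-\varphi$ lies in $V_J=\sum_{s\in J}\R\alpha_s$.

\begin{lem}\label{lem:cap}
Let $L\subseteq J$ and $a\in A_J$, and suppose that $(a,s)$ is $k$-bounded for all $s\in J\setminus L$. Then $Z\cap aA_L=cA_L^+$ for some $c$.
\end{lem}

\begin{proof}
We first show that this set is nonempty. Suppose that the highest layer $m$ involved in $f^a$ satisfies $m>k$. Its weights are supported on $I_L$. If $x$ is nonnegative on all the $\alpha_i$, then $w_Lx$ is nonpositive on the $\alpha_i$ with $i\in I_L$. By Lemma~\ref{lem:top}(3), applied in layer $m$, we get $f^{a\Delta_L}\in R_{\le m-1}$. Hence $a\Delta_L^r\in Z$ for large $r$.

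Next we show that $Z$ is bounded below. Choose $N\ge-k$ with $R_{\le-N}\subseteq(R_{\le0})^g$. Let $b\in Z$ and $j\in I_J$. By Proposition~\ref{prop:pointed}(2), $\chi_{j,-N}^b$ involves no letter of $I_J$ above layer $k$. It involves no other letter at all, so it lies in $R_{\le k}$.

Put $\xi_J=\prod_{j\in I_J}\chi_{j,0}$. By Eq.~\eqref{eq:action} and Lemma~\ref{lem:unfold}(2), $\Delta_J$ shifts $\xi_J$ down by one layer, up to sign. Hence $\Delta_J^{k+N}b$ belongs to $Y=\{b'\in A_J\mid\xi_J^{b'}\in R_{\le0}\}$. Now $1\in Y$, and no $\sigma_s^{-1}$ lies in $Y$, by Lemma~\ref{lem:top}(2). Lemma~\ref{lem:meet} then gives $Y=A_J^+$. Therefore $b\ge\Delta_J^{-k-N}$.

So $Z\cap aA_L$ is nonempty and its lengths are bounded below. By Lemma~\ref{lem:meet} it is closed under meets in $aA_L$, so it has a least element $c$, and it equals $cA_L^+$.
\end{proof}

Taking $L=J$ gives $Z=cA_J^+$; we keep this notation $c$ from now on. Taking $|J\setminus L|\le2$ shows that each $k$-bounded vertex, and each pair of adjacent $k$-bounded vertices, contains a chamber of $Z$. In particular, (c) holds.

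\subsection{Apartments}
For $h\in Z$, the \emph{apartment of $h$} is the set of vertices $(h\mathbf w,s)$, with $w\in W_J$ and $s\in J$. They are all $k$-bounded. We attach to $(h\mathbf w,s)$ the vector $w\omega_s$ of the Coxeter fan of $W_J$ in $V_J^*$.

Let $\Pi_h$ be the set of $\beta\in\pr\Pi(f^h)$ such that $\beta-\varphi\in V_J$. Define a convex function on $V_J^*$ by
$$
F_h(x)=\max\{\langle x,\beta-w\varphi\rangle\mid\beta\in\Pi_h,\ w\in W_J\}.
$$

\begin{lem}\label{lem:F}
Let $h\in Z$.
\begin{enumerate}
\item The function $F_h$ is linear on each cone of the Coxeter fan, and $F_h(w\omega_s)=d_k(h\mathbf w,s)-\varphi_s$.
\item If $h\sigma_s^{-1}\in Z$ and $\langle x,\alpha_s\rangle\ge0$, then $F_h(sx)\ge F_h(x)$.
\item If $h\sigma_s^{-1}\in Z$ and $F_h(\pm\alpha_s^\vee)=0$, then $E(f^{h\sigma_s})=E(f^h)$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $x$ to $V$ and put $x'=x+N\sum_{t\notin J}\omega_t$. For large $N$,
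$$
F_h(x)=\eta_{f^h}(x')+\max_{w\in W_J}\langle x',-w\varphi\rangle .
$$
The last term is $W_J$-invariant. By Definition~\ref{def:level}(2), it equals $-\langle x',\varphi\rangle$ when $x$ is dominant. So Lemma~\ref{lem:top}(3) gives $F_h(wx)=\langle x,\beta_k(h\mathbf w)-\varphi\rangle$ for dominant $x$, which is (1).

For (2), the space $E(f^h)$ consists of right $U_i$-invariants for all $i\in I_s$. Apply Lemma~\ref{lem:top}(4) successively to the commuting reflections $s_i$, $i\in I_s$.

In (3), we have $\langle\alpha_s^\vee,\beta-w\varphi\rangle=0$ for all $\beta\in\Pi_h$ and $w\in W_J$. Taking $w=1$ and $w=s$ shows that $\alpha_s^\vee$ vanishes on $\Pi_h$.

Let $e\neq0$ be a homogeneous component, of weight $\gamma$, of an element of $E(f^h)$, and let $i\in I_s$. Then $\pr\gamma\in\Pi_h$, so $\pr(\gamma-\alpha_i)\notin\Pi_h$. Hence $e$ vanishes on $e_i\cU$, as well as on $\cU e_i$. It is therefore a linear form on the $\mathfrak{sl}_2$-module $\cU(\n^{s_i})$ that vanishes on the image of $e_i$. This forces $\langle\alpha_i^\vee,\gamma\rangle\le0$. By Eq.~\eqref{eq:fold}, equality holds for every $i\in I_s$.

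Thus $e$ is $\mathfrak{sl}_2$-invariant, and its restriction to $U^{s_i}$ is fixed by $\bar s_i$. Since $e$ is also $U_i$-invariant on both sides, Lemma~\ref{lem:top}(1) shows that each $\sigma_i$, $i\in I_s$, leaves the top space unchanged.
\end{proof}

Following a line segment through the fan, we deduce three facts from convexity and Lemma~\ref{lem:F}(1).
\begin{enumerate}
\item[(i)] Any two vertices of an apartment that are below the level are joined by a path below the level.
\item[(ii)] If an apartment has a vertex below the level, then each of its vertices on the level has a neighbour below the level.
\item[(iii)] If $F_h\ge0$, then two vertices of the apartment of $h$ that are on the level are joined by a path on the level, unless their vectors are opposite.
\end{enumerate}
Indeed, in (i) and (ii) the function $F_h$ is negative on the interior of the segment. So the segment avoids the origin, and each cone meeting its interior has a generator where $F_h<0$. In (iii), $F_h$ vanishes on the segment, hence on each cone whose relative interior meets it.

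\subsection{Removing a square}\label{ss:square}
Let $y=(cp,t)$, where $p\in A_J^+$ is not the lift of an element of $W_J$. Consider the shortest non-reduced suffix of a positive word for $p$. It shows that $p=p_0\sigma_s\sigma_s\mathbf w$, with $p_0\in A_J^+$ and $\ell(sw)>\ell(w)$. Put
$$
h=cp_0\sigma_s,\qquad y'=(h\mathbf w,t).
$$
Both $y$ and $y'$ lie in the apartment of $h$, with vectors $sw\omega_t$ and $w\omega_t$. We have $h\sigma_s^{-1}\in Z$ and $\langle w\omega_t,\alpha_s\rangle\ge0$. So Lemma~\ref{lem:F} gives
\begin{equation}\label{eq:square}
d_k(y')\le d_k(y).
\end{equation}
Moreover, the chamber $h\mathbf w\in Z\cap y'$ has smaller length than $cp$.

\begin{proof}[Proof of Theorem~\ref{thm:descent}(a)]
Let $y=(cp,t)$ be below the level. If $p$ is not a lift, then $y'$ is below the level by Eq.~\eqref{eq:square}, and (i) joins $y$ to $y'$. By induction on the length of $p$, the vertex $y$ is joined below the level to a vertex of the apartment of $c$. We conclude by (i) in that apartment.
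\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}(b)]
Suppose that some vertex is below the level. By the previous proof, the apartment of $c$ contains such a vertex. Call a vertex on the level \emph{good} if it has a neighbour below the level.

If $z$ is on the level, then $(k,\varphi)$ is a level for $\cC\cap z$. By statement (b) for this smaller residue, a vertex on the level that is adjacent to a good vertex is good.

Let $y$ be on the level, of type $t$, and put $L=J\setminus\{t\}$. By Lemma~\ref{lem:cap}, $Z\cap y=cpA_L^+$ for some $p\in A_J^+$. We show that $y$ is good by induction on the length of $p$. If $p$ is a lift, we apply (ii) to the apartment of $c$.

Otherwise, take $s,w,h,y'$ as above. If $F_h$ takes a negative value, then $y$ is good by (ii). So assume $F_h\ge0$. By Eq.~\eqref{eq:square} the vertex $y'$ is on the level, and it is good by induction. If the vectors of $y$ and $y'$ are not opposite, then $y$ is good by (iii) and the preceding observation.

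There remains the case $sw\omega_t=-w\omega_t$. Then $w\omega_t$ is proportional to $\alpha_s^\vee$, so $F_h(\pm\alpha_s^\vee)=0$. By Lemma~\ref{lem:F}(3) and Lemma~\ref{lem:top}(1),
\begin{equation}\label{eq:same}
E(f^{cpb})=E(f^{h\sigma_s\mathbf wb})=E(f^{h\mathbf wb})\qquad\text{for all }b\in A_J^+ .
\end{equation}
For $r\in L$ we have $cp\sigma_r^{-1}\notin Z$. By Lemma~\ref{lem:top}(2) and Eq.~\eqref{eq:same} with $b=1$, we also have $h\mathbf w\sigma_r^{-1}\notin Z$. Lemma~\ref{lem:cap} now gives $Z\cap y'=h\mathbf wA_L^+$.

Since $y'$ is good, some vertex $(h\mathbf wb,r)$ with $b\in A_L^+$ and $r\in L$ is below the level. By Eq.~\eqref{eq:same}, so is $(cpb,r)$. This is a neighbour of $y$, so $y$ is good.
\end{proof}

The proof of the descent theorem is complete.

\section{Positivity, periodic chains and the proofs of the main results}\label{se:proofs}

We first deduce Theorem~\ref{thm:pos}. We then restrict the action to constant chains and to rational loops.

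\subsection{Proof of Theorem~\ref{thm:pos}}
Let $Z=\{g\in A\mid\xi^g\in R_{\le0}\}$. It contains $A^+$. The pair $(0,0)$ is a level for the $S$-residue $A$, so $Z$ is connected by galleries, by Theorem~\ref{thm:descent}(c). To prove that $Z=A^+$, it is therefore enough to show:
$$
p\in A^+\ \text{ and }\ p\sigma_s^{-1}\in Z\quad\Longrightarrow\quad p\sigma_s^{-1}\in A^+ .
$$
We use induction on the length of $p$. The case $p=1$ does not occur, since $\xi$ is not right $U_i$-invariant. So $p\sigma_t^{-1}\in A^+$ for some $t$, and we may assume $t\ne s$.

By Eq.~\eqref{eq:diamond}, $p\mathbf w^{-1}\in Z$ for all $w\in W_{\{s,t\}}$. By induction, the elements $p\sigma_t^{-1}$, $p\sigma_t^{-1}\sigma_s^{-1}$, \dots\ of this form lie successively in $A^+$. Their lengths are nonnegative, so $m_{st}<\infty$ and $p\Delta_{\{s,t\}}^{-1}\in A^+$. Hence $p\sigma_s^{-1}\in A^+$.

If $g$ acts trivially on $R$, then $g$ and $g^{-1}$ both lie in $A^+$, so $g=1$.\qed

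\smallskip
The action of $A$ factors through $A'$, which gives the following.

\begin{cor}\label{cor:embed}
The homomorphism $A\to A'$ is injective.
\end{cor}

\subsection{Constant chains}
The constant chains form an invariant copy of $U$. Pointedness guarantees that no information is lost on it.

\begin{prop}\label{prop:constant}
Suppose that $W$ is irreducible and infinite, with all $m_{st}$ ($s\ne t$) in $\{2,3,\infty\}$. Let $g\in A$. If, for every $i$, the restriction of $\chi_{i,0}^g$ to constant chains is a multiple of $\chi_i$, then $g=1$.
\end{prop}

\begin{proof}
Let $\bigotimes_mf_m$ be the leading term of $\chi_{i,0}^g$. It restricts to the product $\prod_mf_m$, which is nonzero because $\C[U]$ is a domain. All other components restrict to functions of smaller weight. So $\prod_mf_m$ has weight $\alpha_i$, and the leading term is a multiple of some $\chi_{i,m_i}$.

By Proposition~\ref{prop:pointed}(3), there is a single $m$ such that $\chi_{i,0}^g$ is a multiple of $\chi_{i,m}$ for all $i$. Replacing $g$ by $g^{-1}$ replaces $m$ by $-m$, so we may assume $m\le0$.

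If $m<0$, then $\xi^{g\mathbf w^{-1}}\in R_{\le0}$ for all $w\in W$. By Theorem~\ref{thm:pos}, all the $g\mathbf w^{-1}$ lie in $A^+$, which is impossible since $W$ is infinite. So $m=0$. Then $g$ and $g^{-1}$ both lie in $A^+$, and $g=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nil}}
By Corollary~\ref{cor:embed}, $P$ embeds in the pure subgroup of $A'$. So we may assume that all labels lie in $\{2,3,\infty\}$. After adding one generator joined to all the others by the label $\infty$, we may also assume that $W$ is irreducible and infinite.

The group $A$ acts on the space $U$ of constant chains and fixes the identity. Identify $\n$ with the fixed subalgebra of $\vartheta$ by $y\mapsto y+\vartheta(y)$. By Eq.~\eqref{eq:simple}, the differential of $\sigma_i$ at the identity becomes $\Ad\bar s_i$.

The group $P$ is normally generated by the $\sigma_i^2$, and $(\Ad\bar s_i)^2\in H$. So there is a homomorphism $\varepsilon:P\to H$ such that $p$ and $\varepsilon(p)$ have the same differential. Since $P$ commutes with $H$, the map $p\mapsto p\circ\varepsilon(p)$ is a homomorphism from $P$ to the group of automorphisms of $U$ that are tangent to the identity. It is injective by Proposition~\ref{prop:constant}.

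Let $\mathfrak m\subset\C[U]$ be the ideal of the identity. An automorphism tangent to the identity acts trivially on each $\mathfrak m^r/\mathfrak m^{r+1}$. So the group induced by $P$ on $\C[U]/\mathfrak m^n$ is nilpotent, and it is torsion-free because the characteristic is zero. As $\bigcap_n\mathfrak m^n=0$, these quotients separate the elements of $P$.\qed

\subsection{Rational loops}\label{ss:loops}
Suppose now that $(a_{ij})$ is indecomposable, symmetric and of affine type, and that $I=S$. It is then untwisted. Let $G\subseteq\mathrm{SL}_N$ be the simply connected simple group of the underlying finite type, with opposite maximal unipotent subgroups $U_0^\pm$. We have
$$
U=\{u\in G(\C[[t]])\mid u(0)\in U_0^+\},
$$
and the elements $x_i(a)$, $y_i(a)$, $\bar s_i$ lie in $G(\C[t^{\pm1}])$. The anti-automorphism $u\mapsto u^{\mathsf T}=\vartheta(u)^{-1}$ exchanges $x_i(a)$ and $y_i(a)$, and it inverts $\bar s_i$. It maps $U$ onto
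$$
U^-=\{u\in G(\C[[t^{-1}]])\mid u(\infty)\in U_0^-\}.
$$

Encode a chain of period two by the pair $(u_+,u_-)=(u_0,u_1^{\mathsf T})\in U\times U^-$. Put $a=\chi_i(u_0)$ and $b=\chi_i(u_1)$. We have $\bar s_iy_i(-b)=x_i(b)\bar s_i$ and $\bar s_i^{-1}y_i(a)=x_i(-a)\bar s_i^{-1}$. So Eq.~\eqref{eq:simple} shows that $\sigma_i$ acts on both members of the pair by the same formula:
\begin{equation}\label{eq:loop}
u_\pm\longmapsto x_i(b)\,\bar s_i\;u_\pm\;x_i(-a)\,\bar s_i^{-1}.
\end{equation}

Let $\Gamma$ be the set of $\gamma\in G(\C(t))$ whose expansion at $0$ lies in $U$ and whose expansion at $\infty$ lies in $U^-$. Taking expansions embeds $\Gamma$ in the set of chains of period two. For $D\in\C[t]$ with $D(0)\ne0$, let
$$
\Gamma_D=\{\gamma\in\Gamma\mid\text{the matrix }D\gamma\text{ has entries in }\C[t]\}.
$$

\begin{prop}\label{prop:loops}
Each $\Gamma_D$ is an affine algebraic set of finite dimension, on which $A$ acts by algebraic automorphisms. An element of $A$ that acts trivially on every $\Gamma_D$ is trivial.
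\end{prop}

\begin{proof}
Since $\gamma$ is regular at $\infty$, the entries of $D\gamma$ have degree at most $\deg D$. The conditions defining $\Gamma_D$ are polynomial in their coefficients, and $a$, $b$ are polynomial functions of these coefficients.

By Eq.~\eqref{eq:loop}, $\sigma_i$ multiplies $\gamma$ on both sides by elements of $G(\C[t^{\pm1}])$. The same holds for $\sigma_i^{-1}$, because $\sigma_i$ exchanges the values of $a$ and $b$. The resulting loop $\gamma'$ lies in $\Gamma$. The entries of $D\gamma'$ are Laurent polynomials that are regular at $0$, so $\gamma'\in\Gamma_D$. This proves the first claim.

Over any field, $G$ is generated by its root subgroups, and $\C(t)$ is dense in $\C((t))\times\C((t^{-1}))$. Hence any pair in $U\times U^-$ agrees, to any given order, with the expansions of an element of $\Gamma=\bigcup_D\Gamma_D$. An element of $R$ depends on finitely many Taylor coefficients. So if $g$ acts trivially on $\Gamma$, then $\chi_{i,0}^g$ and $\chi_{i,0}$ agree on all chains of period two, and in particular on constant chains. By Proposition~\ref{prop:constant}, $g=1$.
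\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:rf}}
Residual finiteness passes to subgroups and to finite direct products. So we may assume that $W$ is irreducible. By Corollary~\ref{cor:embed} and Lemma~\ref{lem:unfold}(3), we may further assume that we are in the situation of \S\ref{ss:loops}.

Let $1\ne g\in A$. By Proposition~\ref{prop:loops}, $g$ has a nontrivial image in $\operatorname{Aut}(\Gamma_D)$ for some $D$. By a theorem of Bass and Lubotzky \cite{BL}, every finitely generated group of automorphisms of an affine scheme of finite type over $\C$ is residually finite. So $g$ survives in a finite quotient of $A$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Finitely generated residually finite groups are Hopfian, and residually torsion-free nilpotent groups are bi-orderable. By \cite{HW}, $W$ has a subgroup of finite index that embeds in a right-angled Artin group, and this subgroup is therefore left-orderable. Its preimage in $A$ is an extension of it by $P$, hence is left-orderable.
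\end{proof}

\end{document}
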